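\documentclass[11pt,leqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,times}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\dirbw}{\textsc{DirectedBandwidth}}
\newcommand{\digbw}{\textsc{DigraphBandwidth}}
\newcommand{\bw}{\mathrm{bw}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\hV}{\widehat V}

\title{Polylogarithmic Local Density Gaps for Directed Bandwidth Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ordering the vertices of a graph so that every edge is short is a classical problem, called Bandwidth. The obvious obstruction to a good ordering is a ball with many vertices and small radius. Feige proved that, up to a polylogarithmic factor, there is no other obstruction. His proof goes through Euclidean embeddings, and it does not apply to the directed variants, such as finding a topological ordering of an acyclic digraph with short arcs.

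We prove the directed analogue of Feige's theorem. Let $D$ be the largest density of a set of vertices that are all close to one center in both directions. Then the optimal directed bandwidth lies between $D$ and $O(D\log^2 n)$. This holds for topological orderings, for the one-sided bandwidth of arbitrary digraphs, and for any system of difference constraints with nonnegative integer lengths. The proof is a deterministic polynomial time algorithm that builds the ordering out of distance functions, using only shifts, minima and maxima.
\end{abstract}

\section{Introduction}

Placing the vertices of a graph on a line with all edges short is a basic layout problem. In sparse matrix computations and in scheduling the edges have directions, and the two directions are treated differently. There are two standard ways to formalize this, due to Garey, Graham, Johnson and Knuth \cite{GGJK78} and to Jain, Kanesh, Lochet, Saurabh and Sharma \cite{JKLSS19} respectively.

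\begin{definition}\label{def:problems}
Given an acyclic digraph $G=(V,E)$ with $n$ vertices, the \dirbw\ problem asks for a bijection $\pi:V\to\{1,\dots,n\}$ such that $0<\pi(v)-\pi(u)\le b$ for all $(u,v)\in E$, with $b$ as small as possible.

Given an arbitrary digraph, the \digbw\ problem asks for a bijection $\pi$ such that $\pi(v)-\pi(u)\le b$ for all $(u,v)\in E$, with $b$ as small as possible. Arcs that point backwards may be arbitrarily long.
\end{definition}

For undirected graphs there is a simple lower bound, going back to Chv\'atal \cite{Chv70}. An ordering of bandwidth $b$ puts a ball of radius $r$ into at most $2br+1$ positions. Hence the bandwidth is at least the \emph{local density}, the maximum over all balls of the size divided by $2r+1$. Feige \cite{Fei00} showed that this bound is tight up to a factor $O(\log^{3.5}n\sqrt{\log\log n})$, and Krauthgamer, Lee, Mendel and Naor \cite{KLMN05} improved the factor to $O(\log^{3.5}n)$. Dunagan and Vempala \cite{DV01} obtained an $O(\log^3n\sqrt{\log\log n})$ approximation from a semidefinite relaxation. Constant factor approximation is NP-hard \cite{DFU11}. Obstructions to small undirected bandwidth were studied recently by Chudnovsky, Lokshtanov and Nevo \cite{CLN26}.

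The published results that we know for the directed problems are of a different kind. Karpinski, Wirtgen and Zelikovsky \cite{KWZ97} gave a $2$-approximation for \dirbw\ on dense instances. Jain et al.\ \cite{JKLSS19} gave exact and approximate algorithms for \digbw\ that run in exponential time. Bodlaender and Mallem \cite{BM26} showed that \dirbw\ is XNLP-complete when parameterized by $b$, even on directed trees. None of these describes what forces the directed bandwidth to be large.

The undirected local density is not the answer. Consider a directed path on $n$ vertices with one more arc, from its first vertex to its last. The underlying graph is a cycle, but the only topological ordering has bandwidth $n-1$. The undirected method also breaks down. It embeds the graph in Euclidean space and projects onto a random line, and this forgets the directions of the arcs.

\subsection{Our results}

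In this paper we identify the obstruction. For \digbw, let $d(u,v)$ be the length of a shortest directed path from $u$ to $v$. For \dirbw, allow paths to use arcs in either direction, and let $d(u,v)$ be the least number of arcs used in the forward direction. In both cases an ordering of bandwidth $b$ satisfies $\pi(v)-\pi(u)\le b\cdot d(u,v)$. So the bandwidth is at least the \emph{directed local density}
\begin{equation}\label{eq:density}
D=\max_{v\in V,\ r\in\{0,1,2,\dots\}}\ \frac{|\{u\in V: d(v,u)\le r\text{ and }d(u,v)\le r\}|}{2r+1}.
\end{equation}
In the example above all distances are at most $1$, so $D\ge n/3$. We prove that this bound is always nearly tight.

\begin{theorem}[informal]\label{thm:informal-dag}
Every acyclic digraph with directed local density $D$ has a topological ordering in which every arc has length $O(D\log^2n)$.
\end{theorem}

\begin{theorem}[informal]\label{thm:informal-digraph}
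Every digraph with directed local density $D$ has an ordering in which every forward arc has length $O(D\log^2n)$.
\end{theorem}

Both are special cases of Theorem~\ref{thm:main}. The orderings are found in deterministic polynomial time. The algorithm is therefore also an $O(\log^2n)$ approximation, and a single pair $(v,r)$ in \eqref{eq:density} certifies the quality of its output. Undirected graphs are the special case of symmetric digraphs, and there too our factor is smaller than that of \cite{KLMN05}.

A factor of $\Omega(\log n)$ is necessary in both theorems. A bipartite expander of bounded degree has bandwidth $\Omega(n)$, and its balls of radius $r$ have $2^{O(r)}$ vertices. Directing every edge both ways, or from one side to the other, gives instances with $D=O(n/\log n)$. We do not determine the exact worst-case ratio between these two bounds.

\subsection{Our techniques}

We look for an integer function $f$ on the vertices with $f(v)-f(u)\le d(u,v)$ that takes no value too often. Sorting by $f$ then gives the ordering. Such functions cannot be negated, but they can be shifted and combined by minima and maxima.

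This suggests divide and conquer. Cut the vertex set along a thick band of layers around a ball, lay out the two sides recursively, and place them one after the other. To restore the constraints, take the median of the two layouts and the function that numbers the layers of the band. The band then acts as a ramp that runs alongside the two layouts from one end to the other.

The difficulty is that region growing only makes the band sparse \emph{on average}. A single layer may hold most of the band, and the ramp would send all of it to one position. Our main step (Lemma~\ref{lem:ramp}) repairs such layers. We lay out a heavy layer recursively, and make room for it by letting the parts of the ramp before and after it overlap. If these parts are themselves too heavy, we first merge them into the heavy layer. A vertex takes part in only $O(\log n)$ such steps, so the ramp keeps half of its length.

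Many ramps and repaired layers may cover the same position. We control this by shifting them against each other and tracking an exponential moment of the load. Random delays were used in this way for packet routing by Leighton, Maggs and Rao \cite{LMR94}, and choosing them through an exponential moment is Raghavan's method of pessimistic estimators \cite{Rag88}.

The bands come from the directed region growing of Leighton and Rao \cite{LR99}. To lose only one logarithm over the whole recursion, we charge each cut to a growth ratio and let these ratios telescope. This idea is due to Seymour \cite{Sey95}, and it appears without a $\log\log n$ loss in the work of Fakcharoenphol, Rao and Talwar \cite{FRT04}. We choose the center of each ball greedily; see Anand \cite{Ana26} for recent uses of greedy region growing in other layout problems. All the proofs below are self-contained.

\section{Constraint graphs and layouts}

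We first describe a common generalization of the two problems. We then reduce the search for an ordering to the search for a function with small level sets, and fix the parameters used in the rest of the paper.

\subsection{Constraint graphs}

\begin{definition}
A \emph{constraint graph} $\Gamma$ is a digraph on a set $V$ of $n\ge2$ vertices, with a nonnegative integer length $c(u,v)$ on each arc, such that the arcs of length $0$ form no directed cycle. A bijection $\pi:V\to\{1,\dots,n\}$ has \emph{width at most $b$} if
\[
\pi(v)-\pi(u)\le b\cdot c(u,v)\qquad\text{for every arc }(u,v).
\]
Let $\bw(\Gamma)$ be the least integer $b\ge1$ for which such a bijection exists. Let $d$ be the directed shortest path distance, which may be infinite, and define $D=D(\Gamma)$ by \eqref{eq:density}.
\end{definition}

For \digbw, give every arc length $1$. For \dirbw, give every arc length $1$ and add its reverse with length $0$. The distance $d$ is then the one described in the introduction.

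We have $1\le D\le\bw(\Gamma)$. Indeed, if $\pi$ has width at most $b$, then each vertex $u$ counted in \eqref{eq:density} has $|\pi(u)-\pi(v)|\le br$, and there are at most $2br+1\le b(2r+1)$ such vertices.

For the upper bound we may delete all arcs of length at least $n$. They constrain no ordering, and deleting them does not increase $D$. We subdivide every other arc of length at least $2$ into arcs of length $1$. This gives a vertex set $\hV\supseteq V$ of polynomial size, and does not change distances within $V$. From now on \emph{all arcs have length $0$ or $1$}. Functions are defined on $\hV$, but only vertices of $V$ are ever counted. For real $r\ge0$ we write
\[
B^+(v,r)=\{u\in V: d(v,u)\le r\},\qquad B^-(v,r)=\{u\in V: d(u,v)\le r\}.
\]

\subsection{Valid functions}

Call $f:\hV\to\mathbb Z$ \emph{valid} if $f(v)-f(u)\le c(u,v)$ for every arc $(u,v)$. Constant functions are valid. So is $d(v,\cdot)$, once it is truncated from above. Valid functions are closed under adding an integer, and under pointwise minimum and maximum.

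\begin{observation}\label{obs:sort}
If a valid function $f$ takes each value at most $X$ times on $V$, then an ordering of width at most $2X$ can be computed from $f$ in polynomial time.
\end{observation}
\begin{proof}
Sort $V$ by $f$. Break ties so that $v$ precedes $u$ whenever $(u,v)$ is an arc of length $0$. This is possible because these arcs form no cycle, and it satisfies all of them. If $(u,v)$ is an original arc of length $c\ge1$, then $f(v)\le f(u)+c$. Hence $\pi(v)-\pi(u)\le(c+1)X\le2Xc$.
\end{proof}

\subsection{Layouts and splits}

We fix the parameters
\[
\lambda=\lceil\ln n\rceil,\qquad A=120,\qquad S=120\lambda,\qquad K=\lceil288\,ASD\rceil,\qquad q=1+\frac1K .
\]
Thus $K=O(D\log n)$. For $m\ge K$ put $R(m)=\lceil2Am/K\rceil$, so that
\begin{equation}\label{eq:R}
2Am/K\le R(m)\le3Am/K .
\end{equation}
No attempt has been made to optimize the constants.

\begin{definition}
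A \emph{layout} of a set $W\subseteq V$ is an integer $L\ge1$, called its \emph{length}, together with a valid function $f:\hV\to\{1,\dots,L\}$. Its \emph{load} at position $t$ is $X(t)=|\{v\in W:f(v)=t\}|$. Its \emph{weight} is
\[
Z=\sum_{t=1}^Lq^{X(t)} .
\]
The layout is \emph{good} if $Z\le A|W|/K$.
\end{definition}

The weight bounds both the length and the loads, since $L\le Z$ and $q^{X(t)}\le Z$.

\begin{definition}
Let $U\subseteq V$ with $|U|\ge K$, and let $N=4R(|U|)$. A \emph{split} of $U$ is a valid function $h:\hV\to\{0,\dots,N+1\}$. Its two \emph{sides} are
\[
U^-=\{v\in U:h(v)\le N\},\qquad U^+=\{v\in U:h(v)\ge1\},
\]
and its \emph{band} is $U^-\cap U^+$. The split is \emph{thin} if the size $\mu$ of the band satisfies $\mu\le K$ or $\mu\le|U|/(40\lambda)$.
\end{definition}

The two sides cover $U$, and the band belongs to both. Thus $|U^-|+|U^+|=|U|+\mu$.

\section{Orderings from local density}

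This section proves Theorems~\ref{thm:informal-dag} and~\ref{thm:informal-digraph}, in the following precise form.

\begin{theorem}\label{thm:main}
Every constraint graph $\Gamma$ on $n$ vertices satisfies
\[
D(\Gamma)\le\bw(\Gamma)\le O\big(D(\Gamma)\log^2n\big).
\]
An ordering that attains the upper bound can be found in deterministic polynomial time.
\end{theorem}

The proof uses three lemmas. Lemma~\ref{lem:tree} splits a set recursively so that the bands are small in total, and it is the only place where local density is used. Lemma~\ref{lem:ramp} turns a thin split into a ramp with evenly spread load. Lemma~\ref{lem:glue} uses the ramp to join layouts of the two sides. We state the lemmas and deduce the theorem in Section~\ref{sec:construction}, and then prove them in Sections~\ref{sec:tree}, \ref{sec:ramp} and~\ref{sec:glue}.

\subsection{Construction}\label{sec:construction}

\begin{lemma}[Decomposition]\label{lem:tree}
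Given $W\subseteq V$ with $|W|\ge K$, one can compute in polynomial time a binary tree of subsets of $W$, with root $W$, such that the following hold.
\begin{enumerate}
\item[(i)] Every node has size at least $K$, and every leaf has size at most $4K$.
\item[(ii)] Every internal node $U$ has a thin split whose sides are proper subsets of $U$ and are the children of $U$.
\item[(iii)] For every node $U$, the sum $M(U)$ of the band sizes in the subtree rooted at $U$ is at most $|U|/16$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Ramp]\label{lem:ramp}
Let $h$ be a thin split of $U$, with band $B$ of size $\mu$, and let $N=4R(|U|)$. Suppose that every subset of $B$ of size at least $K$ has a good layout. Then there are an integer $L\ge N/2$ and a valid function $g:\hV\to\{0,\dots,L+1\}$ such that
\begin{enumerate}
\item[(i)] $g=0$ wherever $h=0$, and $g=L+1$ wherever $h=N+1$;
\item[(ii)] the loads $Y(t)=|\{v\in B:g(v)=t\}|$ satisfy $\sum_{t=1}^L\big(q^{Y(t)}-1\big)\le8A\mu/K$.
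\end{enumerate}
The function $g$ is computed in polynomial time, with requests for good layouts of subsets of $B$. The sizes of the requested sets sum to at most $8\lambda\mu$, and there are no requests if $\mu\le K$.
\end{lemma}

\begin{lemma}[Gluing]\label{lem:glue}
Let $h$, $\mu$ and $g$ be as in Lemma~\ref{lem:ramp}. Given good layouts of $U^-$ and $U^+$ with weights $Z^-$ and $Z^+$, one can compute in polynomial time a layout of $U$ with weight at most $Z^-+Z^++8A\mu/K$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main} from Lemmas~\ref{lem:tree}, \ref{lem:ramp} and~\ref{lem:glue}]
We show by induction on $|W|$ that every $W\subseteq V$ with $|W|\ge K$ has a good layout. Take the tree of Lemma~\ref{lem:tree}. Working up from the leaves, we give each node $U$ a layout of weight
\begin{equation}\label{eq:node}
Z(U)\le\frac{55\,(|U|+M(U))+8A\,M(U)}{K}.
\end{equation}
Such a layout is good, because $M(U)\le|U|/16$ and $55\cdot\frac{17}{16}+\frac A2\le A$.

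A leaf gets the constant layout of length $1$. Its weight is $q^{|U|}\le e^4<55\le55|U|/K$.

Now let $U$ be an internal node with band size $\mu$. The band is a proper subset of $W$, so Lemma~\ref{lem:ramp} applies by the induction hypothesis. Lemma~\ref{lem:glue} then gives $Z(U)\le Z(U^-)+Z(U^+)+8A\mu/K$. This implies \eqref{eq:node}, since
\[
M(U)=M(U^-)+M(U^+)+\mu\qquad\text{and}\qquad|U^-|+|U^+|=|U|+\mu .
\]

If $n<K$, apply Observation~\ref{obs:sort} to a constant function. Otherwise $V$ has a good layout, and each of its loads satisfies $q^{X(t)}\le An/K\le n$. Since $\ln q\ge1/(2K)$, this gives $X(t)\le2K\lambda$. By Observation~\ref{obs:sort} there is an ordering of width at most $4K\lambda=O(D\log^2n)$.

It remains to bound the running time. Let $T(m)$ be the largest number of tree nodes processed for a set $W$ of size $m$, including those in recursive requests. The leaves of the tree of $W$ have total size $m+M(W)\le17m/16$, so this tree has at most $m$ nodes. The requested sets have sizes $u_1,u_2,\dots$ with
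\[
\sum_iu_i\le8\lambda M(W)\le\frac{\lambda m}2\qquad\text{and}\qquad u_i\le\frac m{40\lambda},
\]
where the second bound holds because a band that makes a request has $\mu>K$. By induction,
\[
T(m)\le m+\sum_iu_i^2\le m+\frac{m^2}{80}\le m^2 .
\]
Each node takes polynomial time. All weights are rational numbers of polynomial bit length, so they can be compared exactly.
\end{proof}

\subsection{Decomposition: splits with small bands}\label{sec:tree}

\begin{proof}[Proof of Lemma~\ref{lem:tree}]
A set of size at most $4K$ is a leaf. Let $U$ have size $m>4K$, and put
\[
N=4R(m),\qquad\rho(m)=\frac m{24D}.
\]
We write $\rho=\rho(m)$. By \eqref{eq:R} and the choice of $K$, we have $SN\le12ASm/K\le\rho$. Define
\[
\beta(U,v,r)=\min\big\{|U\cap B^+(v,r)|,\ |U\cap B^-(v,r)|\big\},\qquad
\gamma(U)=\max_{v\in U}\beta(U,v,\rho).
\]
The function $\beta$ is nondecreasing in $U$ and in $r$. By \eqref{eq:density}, the two balls of radius $2\rho$ around a vertex share at most $D(4\rho+1)\le m/4$ vertices. Hence
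\begin{equation}\label{eq:small}
\beta(U,v,2\rho)\le\frac{m+m/4}2=\frac{5m}8\qquad\text{for all }v\in U.
\end{equation}

For $v\in U$ and an integer $s\ge0$, the function
\[
h_{v,s}(u)=\min\{N+1,\ \max\{0,\ d(v,u)-s\}\}
\]
is valid. On $V$, it vanishes exactly on $B^+(v,s)$ and is at most $N$ exactly on $B^+(v,s+N)$. For the balls $B^-$ we use the mirror image of this construction: replace $d(v,u)$ by $d(u,v)$ and subtract the final function from $N+1$. This exchanges the two sides of the split, so it is enough to describe the case of $B^+$.

We will designate one side of the split as the \emph{small side}, and define a \emph{rate} $\tau(U)$ such that the band size satisfies
\begin{equation}\label{eq:rate}
\mu\le\tau(U)\cdot|\text{small side}| .
\end{equation}
Both cases below use the inequality $a'-a\le a'\ln(a'/a)$ for $0<a\le a'$.

\medskip\noindent\emph{Case 1: $\gamma(U)\ge K$.}
Let $v$ attain the maximum in the definition of $\gamma(U)$. Choose the direction in which the ball of radius $2\rho$ around $v$ contains fewer vertices of $U$, say $B^+$. For $0\le j\le S$, let
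\[
s_j=\lfloor\rho\rfloor+jN,\qquad a_j=|U\cap B^+(v,s_j)| .
\]
Then $\gamma(U)\le a_0\le\dots\le a_S\le\beta(U,v,2\rho)$.

Fewer than $40\lambda=S/3$ of the indices $j\ge1$ have $a_j-a_{j-1}>m/(40\lambda)$. Among the other indices, choose $j$ to minimize $a_j/a_{j-1}$. The logarithms of all $S$ ratios sum to at most $\ln(m/\gamma(U))$, so
\[
\ln\frac{a_j}{a_{j-1}}\le\tau(U):=\frac2S\ln\frac m{\gamma(U)} .
\]
We use the split $h_{v,s_{j-1}}$, with small side $U\cap B^+(v,s_j)$. Its band has size $a_j-a_{j-1}$. So the split is thin and \eqref{eq:rate} holds. By \eqref{eq:small}, the small side has size between $K$ and $5m/8$. The other side has size at least $3m/8\ge K$, and it does not contain $v$.

\medskip\noindent\emph{Case 2: $\gamma(U)<K$.}
Every $v\in U$ has a ball of radius $\rho$, in one of the two directions, with fewer than $K$ vertices of $U$. At least $m/2$ vertices share a direction, say $B^+$. Call them \emph{eligible}.

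Start with $C=\emptyset$, and repeat the following while $|C|<K$. Choose an eligible vertex $v\notin C$, and let
\[
a_j=|(U\setminus C)\cap B^+(v,jN)|\qquad(0\le j\le S).
\]
We have $1\le a_0\le a_S<K$, and also $a_S\le n$. So some $j\ge1$ has $\ln(a_j/a_{j-1})\le\lambda/S$. Record the function $h_{v,(j-1)N}$, and add $U\cap B^+(v,jN)$ to $C$.

At the end $K\le|C|<2K$. We use the minimum of the recorded functions as the split. Its small side is $C$, and we put $\tau(U)=\lambda/S$. A vertex of the band lies in none of the inner balls $B^+(v,(j-1)N)$. It is therefore counted in $a_j-a_{j-1}$ in the round in which it joins $C$. Summing over the rounds gives \eqref{eq:rate}. In particular $\mu\le K$, so the split is thin. The small side is a leaf. The other side has size more than $2K$, and it does not contain the chosen centers.

\medskip
This proves (i) and (ii). For (iii), we first claim that on any path from a node down to a leaf,
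\begin{equation}\label{eq:path}
\text{the r\kern0pt ates of the nodes at which the path enters the small side sum to at most }\frac1{17}.
\end{equation}
At most one of these nodes is in Case 2, and it contributes $\lambda/S$. Let $U_1\supset U_2\supset\dots\supset U_k$ be the others, with sizes $m_i$. Then $m_{i+1}\le5m_i/8$. Hence $m_{i+2}\le m_i/2$, which means that $2\rho(m_{i+2})\le\rho(m_i)$. If $v$ is the center chosen at $U_{i+2}$, then the small side of $U_{i+2}$ has size at most
\[
\beta\big(U_{i+2},v,2\rho(m_{i+2})\big)\le\beta\big(U_i,v,\rho(m_i)\big)\le\gamma(U_i).
\]
So $m_{i+3}\le\gamma(U_i)$ whenever $i+3\le k$. It follows that the sum of $\ln(m_i/\gamma(U_i))$ over each residue class of $i$ modulo $3$ telescopes to at most $\ln n$. The rates in \eqref{eq:path} therefore sum to at most
\[
\frac{6\lambda}S+\frac\lambda S=\frac7{120}\le\frac1{17}.
\]

Fix a node $U$. The leaves below it have total size $|U|+M(U)$. In \eqref{eq:rate}, the size of the small side is at most the total size of the leaves below that side. Sum \eqref{eq:rate} over the subtree of $U$, and group the terms by leaves. By \eqref{eq:path},
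\[
M(U)\le\frac1{17}\big(|U|+M(U)\big),
\]
which is (iii). In particular the tree has $O(|W|)$ nodes, and it is built in polynomial time.
\end{proof}

\subsection{Ramps: repairing heavy layers}\label{sec:ramp}

Throughout this subsection $h$, $B$, $\mu$ and $N$ are as in Lemma~\ref{lem:ramp}. The \emph{layers} are the sets $h^{-1}(1),\dots,h^{-1}(N)$. Since $h$ is valid, an arc that goes to a higher layer has length $1$ and goes to the next layer.

\begin{definition}
A \emph{block} $P$ consists of a nonempty interval of consecutive layers, an integer $L_P\ge1$ called its \emph{length}, and a function $\phi_P$ from these layers to $\{1,\dots,L_P\}$. We require that
\begin{itemize}
\item $\phi_P=1$ on the first layer and $\phi_P=L_P$ on the last layer;
\item $\phi_P(v)-\phi_P(u)\le c(u,v)$ for every arc $(u,v)$ with both ends in these layers.
\end{itemize}
The \emph{mass} of $P$ is the number of vertices of $B$ in its layers. Let $X_P(t)$ be the number of these vertices with $\phi_P=t$, and put
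\[
\cost(P)=\sum_{t=1}^{L_P}\big(q^{X_P(t)}-1\big).
\]
\end{definition}

Two adjacent blocks $P$ and $Q$ can be \emph{concatenated}: use $\phi_P$ on $P$ and $L_P+\phi_Q$ on $Q$. The result is a block. Indeed, an arc from $P$ to $Q$ has length $1$ and goes from the value $L_P$ to the value $L_P+1$, while an arc from $Q$ to $P$ decreases the value. Lengths, masses and costs add.

We maintain a sequence of adjacent blocks of two kinds. A \emph{pile} is a block of length $1$ and mass greater than $K$. Every other block is \emph{settled}, and will satisfy
\begin{equation}\label{eq:settled}
\cost(P)\le8A\cdot\text{mass}(P)/K .
\end{equation}
The next lemma settles a pile, provided that it has long and light neighbors.

\begin{lemma}\label{lem:overlap}
Let $P,H,Q$ be adjacent blocks, in this order, where $H$ is a pile of mass $s$. Suppose that $P$ and $Q$ each have length at least $2R(s)$, have mass at most $s/4$, and satisfy \eqref{eq:settled}. Given a good layout of the vertices of $B$ in the three blocks, one can compute a single block on the same layers that satisfies \eqref{eq:settled} and has length at most $L_P+L_Q$.
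\end{lemma}
\begin{proof}
Write $R=R(s)$. Let $F$ be the given layout, with length $\ell$, loads $X_F$ and weight $Z_F$. It is a layout of at most $3s/2$ vertices, so
\[
\ell\le Z_F\le\frac{3As}{2K}\le R .
\]
For shifts $a,b\in\{0,\dots,R-1\}$, define
\[
\phi=
\begin{cases}
\min\{\phi_P,\ a+F\}&\text{on }P,\\
a+F&\text{on }H,\\
\max\{\phi_Q+a-b,\ a+F\}&\text{on }Q.
\end{cases}
\]
Put $L=L_Q+a-b$. We have $a+\ell\le L_P$ and $b+\ell\le L_Q$, so $a+\ell\le L\le L_P+L_Q$. Hence $\phi$ takes values in $\{1,\dots,L\}$. It equals $1$ on the first layer of $P$ and $L$ on the last layer of $Q$.

We check the arcs. Inside each of the three blocks, the inequalities are inherited from $\phi_P$, $\phi_Q$ and $F$. On the last layer of $P$, on $H$, and on the first layer of $Q$, we have $\phi=a+F$. This covers all arcs from an earlier block to a later one. An arc $(u,v)$ from a later block to an earlier one has $\phi(u)\ge a+F(u)$ and $\phi(v)\le a+F(v)$, so its inequality follows from the validity of $F$. Thus $\phi$ defines a block.

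A position $t\le a$ has load $X_P(t)$. A position $t>a+\ell$ has load $X_Q(t-a+b)$. For $1\le j\le\ell$, position $a+j$ has load at most $X_P(a+j)+X_F(j)+X_Q(b+j)$. So the new block has cost at most
\begin{equation}\label{eq:three}
\cost(P)+\cost(Q)+\sum_{j=1}^\ell q^{X_F(j)}\,q^{X_P(a+j)}\,q^{X_Q(b+j)} .
\end{equation}
By \eqref{eq:settled} and \eqref{eq:R}, we have $\cost(P)\le2As/K\le R$. For each fixed $j$, the average of $q^{X_P(a+j)}$ over $a$ is therefore at most $1+\cost(P)/R\le2$. The same holds for $Q$ and $b$. Hence some pair $(a,b)$ makes the sum in \eqref{eq:three} at most $4Z_F\le8As/K$, and we find it by trying all pairs. Adding \eqref{eq:settled} for $P$ and $Q$ gives \eqref{eq:settled} for the new block.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:ramp}]
Start with each layer as a block of length $1$. A layer of mass $x\le K$ is settled, and it satisfies \eqref{eq:settled} because $q^x-1\le2x/K$. The other layers are piles. While a pile exists, perform the following step.

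Let $H$ be a pile of least mass $s$. Collect the blocks to the left of $H$ one at a time, starting with the nearest. Stop as soon as one of the following holds, testing them in this order.
\begin{enumerate}
\item[(a)] The collected blocks have total mass greater than $s/4$. Then \emph{merge} them with $H$ into one pile, whose function is the constant $1$. The step ends.
\item[(b)] The collected blocks have total length at least $2R(s)$. Then let $P$ be their concatenation.
\item[(c)] There are no more blocks on this side. Then \emph{discard} $H$ and the collected blocks. The step ends.
\end{enumerate}
If (b) occurs, do the same to the right of $H$. If (b) occurs there too, with concatenation $Q$, then \emph{settle} $H$: replace $P,H,Q$ by the block of Lemma~\ref{lem:overlap}.

That lemma applies, because every pile has mass at least $s$, so that $P$ and $Q$ consist of settled blocks. The set whose layout is requested is a subset of $B$ of size between $s>K$ and $3s/2$. Each step reduces the number of blocks, so there are at most $N$ steps. The remaining blocks are always adjacent. The mass $s$ never decreases from one step to the next, since the only new piles are merged ones.

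\medskip\noindent\emph{Lengths of settled blocks.}
We claim that a block made by settling a pile of mass $s$ has length at most $24As/K$. Consider the last block collected into $P$. It is either a single layer or was made by settling a pile of mass at most $s/4$. By induction, its length is at most $6As/K$. The other blocks of $P$ have total length less than $2R(s)\le6As/K$. So $L_P\le12As/K$. The same holds for $L_Q$, and the claim follows.

\medskip\noindent\emph{Length lost in one step.}
A step with pile mass $s$ reduces the total length of the sequence by at most $30As/K$. To see this, consider the three outcomes.
\begin{itemize}
\item Settling loses at most $L_P+L_Q\le24As/K$.
\item Discarding loses at most $2R(s)\le6As/K$.
\item Merging loses the total length of the blocks collected on one side. All but the last of them have total length less than $2R(s)\le6As/K$. The last one has length $1$, or was made in an earlier step, whose pile had mass at most $s$. Its length is thus at most $24As/K$.
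\end{itemize}

\noindent\emph{Total length lost.}
Fix $v\in B$, and consider the steps in which $v$ belongs to the chosen pile $H$. We claim that the mass of $H$ grows by a factor of at least $5/4$ from one such step to the next. This is clear after a merge. After a discard there is no next step. After settling, the $s$ vertices of $H$ lie in one settled block, and blocks are never broken up. They can return to a pile only by being merged with another chosen pile, of mass at least $s$. Their new pile then has mass at least $2s$. This proves the claim.

The masses lie between $K$ and $n$, so there are at most $\log_{5/4}n\le5\lambda$ such steps. Summing over $v\in B$ gives
\[
\sum_{\text{steps}}s\le5\lambda\mu .
\]
So the requested sets have total size at most $8\lambda\mu$, and the total length lost is at most $150A\lambda\mu/K$. If $\mu\le K$, there are no piles and hence no steps. Otherwise thinness gives $\mu\le|U|/(40\lambda)$, and by \eqref{eq:R} the loss is at most
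\[
\frac{150A|U|}{40K}\le2R(|U|)=\frac N2 .
\]

\noindent\emph{The function $g$.}
At the end, concatenate all remaining blocks into one block of length $L\ge N/2$, and let $g$ be its function on its layers. Put $g=0$ wherever $h$ is below these layers, and $g=L+1$ wherever $h$ is above them. The function $g$ is valid, by the same argument as for concatenation, and it satisfies (i). All remaining blocks are settled, so (ii) follows by adding \eqref{eq:settled} over them.
\end{proof}

\subsection{Gluing: joining two layouts along a ramp}\label{sec:glue}

\begin{proof}[Proof of Lemma~\ref{lem:glue}]
Let $f^-$ and $f^+$ be the two layouts, with lengths $L^-$, $L^+$ and loads $X^-$, $X^+$. Write $R=R(|U|)$ and $\ell=L^-+L^+$. Both layouts are good, so
\[
\ell\le Z^-+Z^+\le\frac{2A|U|}K\le R .
\]
The ramp has $L\ge N/2=2R$. For a shift $a\in\{0,\dots,R-1\}$, define
\[
f=\max\big\{f^-,\ \min\{g-a,\ L^-+f^+\}\big\}.
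\]
This function is valid and takes values in $\{1,\dots,\ell\}$. So it is a layout of $U$.

Let $X^*$ be the list of loads $X^-$ followed by the list of loads $X^+$. Then
\[
\sum_{t=1}^\ell q^{X^*(t)}=Z^-+Z^+ .
\]
There are three possibilities for a vertex $v\in U$.
\begin{itemize}
\item If $h(v)=0$, then $v\in U^-$ and $g(v)=0$. Hence $f(v)=f^-(v)$.
\item If $h(v)=N+1$, then $v\in U^+$ and $g(v)-a>R\ge\ell$. Hence $f(v)=L^-+f^+(v)$.
\item Otherwise $v$ lies in the band, and so in both sides. Then $f(v)$ is one of $f^-(v)$, $L^-+f^+(v)$ and $g(v)-a$.
\end{itemize}
For $1\le t\le\ell$ we have $1\le t+a\le L$. Thus the load of $f$ at $t$ is at most $X^*(t)+Y(t+a)$.

By Lemma~\ref{lem:ramp}(ii), for each fixed $t$ the average of $q^{Y(t+a)}$ over $a$ is at most $1+8A\mu/(KR)$. So for the best shift $a$, the weight of $f$ is at most
\[
(Z^-+Z^+)\Big(1+\frac{8A\mu}{KR}\Big)\le Z^-+Z^++\frac{8A\mu}K .\qedhere
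\]
\end{proof}

\end{document}
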